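\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}{Claim}[section]
\newtheorem{observation}{Observation}[section]
\newtheorem{corollary}{Corollary}[section]

\newcommand{\APS}{\operatorname{APS}}
\newcommand{\MMS}{\operatorname{MMS}}
\newcommand{\E}{\mathbb E}

\title{Nearly Tight Slack for Fair Share Allocations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to doubly logarithmic factors, how much slack is needed
for exact share guarantees with additive indivisible goods. If the
entitlements sum to at most $1-\varepsilon$, then an entitlement cap of order
$\varepsilon/(\log(1/\varepsilon)(\log\log(1/\varepsilon))^4)$ suffices to give
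all agents their AnyPrice Share (APS). The previous cap was of order
$\varepsilon^2/\log(1/\varepsilon)$. For equal entitlements, we obtain a
$1$-out-of-$(n+O(\log n\,(\log\log n)^4))$ maximin share (MMS) allocation,
improving the bound $n+O(\log^2 n)$ of Feige and Grinberg. Conversely, we
construct instances with no $1$-out-of-$(n+\Omega(\log n))$ MMS allocation.
In particular, $1$-out-of-$(n+1)$ MMS allocations need not exist, and no cap
above $O(\varepsilon/\log(1/\varepsilon))$ suffices for APS.
\end{abstract}

\section{Introduction}

When indivisible goods are divided among $n$ agents, a basic benchmark is
the maximin share (MMS) of Budish~\cite{Bud}: the value of the worst bundle in
an agent's best partition into $n$ bundles. These shares cannot always be met
simultaneously, even for additive valuations~\cite{KPW}. The ordinal
relaxation computes each share with $d>n$ bundles instead. How small can $d$
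be? The case $d=n+1$ goes back to Budish. It was recently settled positively
for four agents~\cite{Sch} and has remained open in general.

Successive results gave $d=2n-2$~\cite{AS}, $d=\lfloor3n/2\rfloor$~\cite{HSS},
and $d=4\lceil n/3\rceil$~\cite{AGST}. Ezra and Garbuz~\cite{EG} made the
excess sublinear, with $d=n+O(\sqrt{n\log n})$. Feige and
Grinberg~\cite{FG1,FG2} then reached $d=n+O(\log^2n)$. To our knowledge, no
value $d>n$ had been ruled out.

\paragraph{Unequal entitlements.}
The main theorem of~\cite{EG} concerns the AnyPrice Share (APS) of Babaioff,
Ezra, and Feige~\cite{BEF}. It gives every agent her APS if the entitlements
sum to at most $1-\varepsilon$ and none exceeds
$\varepsilon^2/(2048\log(8/\varepsilon))$. The same paper shows that a
sufficient cap is at most $13\varepsilon$ for small $\varepsilon$. Is a linear
cap enough? A positive answer would give $d=n+O(1)$. We show that the answer is
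negative, and that in both problems the necessary loss is essentially one
logarithm.

\subsection{Model}

There are $n$ agents and a finite set $M$ of goods. Agent $i$ has a nonnegative
additive valuation $v_i$ and an entitlement $b_i>0$, and $W=\sum_i b_i\le1$.
An \emph{allocation} gives the agents pairwise disjoint bundles $A_i$.

\paragraph{The Maximin Share.}
The share $\MMS_i(d)$ is the maximum of $\min_jv_i(B_j)$ over partitions
$(B_1,\ldots,B_d)$ of $M$. An \emph{$\MMS(d)$ allocation} has
$v_i(A_i)\ge\MMS_i(d)$ for all $i$.

\paragraph{The AnyPrice Share.}
With $\pi$ ranging over nonnegative price vectors of total one, let
\[
 \APS_i(b)=\min_\pi\ \max_{A:\,\pi(A)\le b}v_i(A).
\]
An \emph{APS allocation} has $v_i(A_i)\ge\APS_i(b_i)$ for all $i$. Some bundle
of any $d$-partition costs at most $1/d$, so
\begin{equation}\label{eq:apsmms}
 \APS_i(1/d)\ge\MMS_i(d).
\end{equation}

\subsection{Our Contribution}

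Logarithms are natural unless a base is shown, and all implied constants are
absolute. Write $\Lambda(x)=\log x\,(\log\log x)^4$.

\begin{theorem}[APS with nearly linear cap]\label{thm:aps}
There is a constant $\alpha>0$ such that, for $0<\varepsilon\le1/2$, every
instance with $W\le1-\varepsilon$ and
$\max_i b_i\le\alpha\varepsilon/\Lambda(8/\varepsilon)$ has an APS allocation.
\end{theorem}

Taking $b_i=1/d$ and using \eqref{eq:apsmms} gives the following.

\begin{corollary}\label{cor:mms}
Every instance has an $\MMS(d)$ allocation with
$d=n+O(\log n\,(\log\log n)^4)$.
\end{corollary}

\paragraph{Hardness.}
Both bounds are optimal apart from the doubly logarithmic factor.

\begin{theorem}[Logarithmic lower bound]\label{thm:hard}
There is a constant $\eta>0$ such that, for every sufficiently large $n$, some
additive instance with $n$ agents has no $\MMS(n+\lfloor\eta\log n\rfloor)$
allocation.
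\end{theorem}

\begin{corollary}\label{cor:cap}
Let $c^\star(\varepsilon)$ be the supremum of the caps on individual
entitlements that guarantee an APS allocation whenever $W\le1-\varepsilon$.
As $\varepsilon\to0$,
\[
 \Omega\!\left(\frac{\varepsilon}{\log(1/\varepsilon)\,(\log\log(1/\varepsilon))^4}\right)
 \le c^\star(\varepsilon)\le
 O\!\left(\frac{\varepsilon}{\log(1/\varepsilon)}\right).
\]
\end{corollary}

\paragraph{Techniques.}
A market equilibrium assigns the goods common sizes, which occupy
logarithmically many scales. Rounding each scale separately loses a logarithm
per scale. We avoid this by letting agents exchange one good for several
smaller ones, or conversely. For any such pair, an agent accepts the exchange
in at least one direction. This forces the obstructions in different scales to
be nearly aligned, so they can be rounded together. The lower bound uses
logarithmically many scales, each of which wastes a constant amount.

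\subsection{Additional Related Work}

\paragraph{Multiplicative MMS approximation.}
The best attainable fraction of $\MMS(n)$ tends to one as $n$
grows~\cite{FG2}, and it can be $1-\Omega(1/\log n)$~\cite{FG3}. The latter
result and the earlier counterexamples~\cite{KPW,FST,EG2} concern $d=n$.

\paragraph{Bin packing.}
The configuration LP for bin packing has additive gap $O(\log^2n)$ by Karmarkar
and Karp~\cite{KK} and $O(\log n)$ by Hoberg and Rothvoss~\cite{HR}. The gap
was recently shown to be unbounded~\cite{OAI}, and indeed
$\Omega(\log^*n)$~\cite{DA}. Our lower bound does not use these constructions.
It relies on differences between the agents' valuations.

\paragraph{Proof ingredients.}
Capping, the proportional treatment of tails, and the use of a reserve come
from~\cite{EG}. Rounding with checkpoints comes from~\cite{KK} and is applied
to prefix loads in~\cite{FG1}. Gluing small items so that they can replace
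larger ones, combined with partial coloring, is the idea of~\cite{Rot,HR},
where all bins agree on item sizes. Our lower bound perturbs a common base
valuation, as do~\cite{KPW,FST,FG3}. Levels of doubling scale also appear
in~\cite{FG3}.

\subsection{Preliminaries}

\paragraph{Ordered goods.}
By the reduction of~\cite{BL,BK}, it suffices to prove Theorem~\ref{thm:aps}
when $M=[m]$ and $v_i(1)\ge\cdots\ge v_i(m)$ for all $i$.
A \emph{request} is a multiset $B$ of goods, valued additively. Its \emph{load}
$L_B(g)$ is the number of its elements that are at most $g$. With $v_i(m+1)=0$,
\begin{equation}\label{eq:parts}
 v_i(B)=\sum_g L_B(g)\bigl(v_i(g)-v_i(g+1)\bigr).
\end{equation}

\begin{observation}[Realizing requests]\label{obs:hall}
If $\sum_iL_{B_i}(g)\le g$ for every $g$, then some allocation has
$v_i(A_i)\ge v_i(B_i)$ for all $i$.
\end{observation}
Indeed, the $j$th smallest requested element is at least $j$, so it can be
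served by good $j$.

\begin{lemma}[APS certificates~\cite{BEF}]\label{lem:cert}
Agent $i$ has a distribution on bundles of value at least $\APS_i(b_i)$ under
which every good appears with probability at most $b_i$.
\end{lemma}

\begin{lemma}[Partial coloring~\cite{LM}]\label{lem:LM}
Let $\xi\in[-1,1]^k$, let $a_j\in\mathbb R^k$, and let $\theta_j\ge0$ satisfy
$\sum_je^{-\theta_j^2/16}\le k/16$. There is $\xi'\in[-1,1]^k$ with at least
$k/2$ coordinates in $\{-1,1\}$ and
$|\langle a_j,\xi'-\xi\rangle|\le\theta_j\|a_j\|_2$ for all $j$.
\end{lemma}
The published statement has coordinates arbitrarily close to $\pm1$; this
version follows by compactness.

\section{Pricing and Rounding Certificates}\label{sec:tools}

Until Section~\ref{sec:final} we work in the following setting. The number
$c>0$ is sufficiently small, and $H$ is the least power of two with
$H\ge5\log_2(1/c)$. There are at most $c^{-2}$ agents, with $b_i\le c$ and
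$W\le1$, and $1\le m\le c^{-4}$ ordered goods. A \emph{configuration} is a set
$P\subseteq[m]$ together with a number $\lambda_P\ge0$, which will later record
a share of the goods beyond $m$. Agent $i$ has a distribution $D_i$ on at most
$m+2$ configurations, with
\[
 \Pr_{P\sim D_i}(g\in P)=b_i\quad(g\in[m]),\qquad \E_{P\sim D_i}[\lambda_P]\le b_i.
\]

\begin{proposition}\label{prop:core}
There are a set $Z$ of agents and, for each $i\notin Z$, a configuration $P_i$
in the support of $D_i$ and a request $B_i$ with $v_i(B_i)\ge v_i(P_i)$, such
that for some $W'=W+O(cH\log^4H)$,
\[
 \sum_{i\notin Z}L_{B_i}(g)\le(W'-2c|Z|)\,g\quad(g\in[m]),\qquad
 \sum_{i\notin Z}\lambda_{P_i}\le W'-2c|Z|.
\]
\end{proposition}

The agents in $Z$ are \emph{discarded}. The term $2c|Z|$ is a reserve from
which they will be served.

\subsection{Common Sizes from an Equilibrium}

\begin{lemma}[Sizes]\label{lem:prices}
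For every $\kappa_0\ge0$ there are a nonincreasing function
$p:[m]\to(0,\infty)$ with $p\ge1/m$, a number $\Gamma\ge0$, and weights
$0\le x_{iP}\le D_i(P)$ with the following properties. Put
$x_\bot=\sum_i(1-\sum_Px_{iP})$, $\kappa=\kappa_0+\Gamma/(3H)$, and
$W_0=W+cH\kappa_0$. Then:
\begin{enumerate}
\item[(a)] $p(P)\le5$ whenever $x_{iP}>0$;
\item[(b)] $\sum_{i,P}(D_i(P)-x_{iP})\,p(P)\le2\Gamma$;
\item[(c)] $\sum_{i,P}x_{iP}L_P(g)+\kappa/p(g)\le(W_0-2cx_\bot)g$ for all $g$, and
$\sum_{i,P}x_{iP}\lambda_P\le W_0-2cx_\bot$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a probability vector $z=(z_0,\ldots,z_m)$, define
\begin{gather*}
 \pi(g)=\sum_{j=g}^m\frac{z_j}{cj},\qquad p(g)=\pi(g)+\frac1m,\qquad
 q(P)=\pi(P)+\frac{z_0\lambda_P}{c},\\
 x_{iP}=D_i(P)\min\{1,\max\{0,4-q(P)\}\},\qquad
 \Gamma=\sum_{i,P}(D_i(P)-x_{iP})\,q(P).
\end{gather*}
We have $p(P)\le q(P)+1$, and weight is removed only when $q(P)>3$. This gives
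(a), (b), and $x_\bot\le\Gamma/3$. Also $\E_{P\sim D_i}[q(P)]\le b_i/c$. Set
\[
 e_0=2x_\bot+\frac1c\sum_{i,P}x_{iP}\lambda_P,\qquad
 e_g=2x_\bot+\frac1{cg}\Bigl(\sum_{i,P}x_{iP}L_P(g)+\frac\kappa{p(g)}\Bigr).
\]
With $p(m+1)=1/m$, we have
$\sum_g(p(g)-p(g+1))/p(g)\le\log(1+m/c)\le H$. Hence
\[
 \sum_jz_je_j\le2x_\bot+\sum_{i,P}x_{iP}q(P)+\kappa H
 \le\frac{2\Gamma}3+\frac Wc-\Gamma+\kappa H=\frac{W_0}c.
\]
Let $r_j=\max\{0,e_j-W_0/c\}$, a continuous function of $z$. By Brouwer's
theorem, the map $z\mapsto(z+r)/(1+\|r\|_1)$ has a fixed point, at which
$r=\|r\|_1z$. If $r\ne0$, then $e_j>W_0/c$ whenever $z_j>0$, contradicting the
last display. Thus $r=0$, which is (c).
\end{proof}

We call $p(B)$ the \emph{size} of a request $B$.

\subsection{Rounding along Chains}

Consider \emph{choosers} with disjoint sets of \emph{options}, at most
$2^{10H}$ options in all. Each chooser has a probability distribution on her
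options. For a function $f$ on options, let $x(f)$ be its expected sum over the
choosers, and let $X(f)$ be its sum over the options eventually selected. A
\emph{chain} of length $N$ is a sequence of functions $0\le f_1\le\cdots\le f_N$.
Its \emph{top} is $f_N$.

\begin{lemma}[Rounding]\label{lem:round}
Suppose we are given a function $\lambda\ge0$; a family of chains whose tops
sum to at most $F\ge1$ on every option; and at most $2^{10H}$ functions
$\varphi_1,\varphi_2,\ldots$ with values in $[0,A]$, such that
$\sum_t|\varphi_t-\varphi_{t-1}|\le V$ on every option, where $\varphi_0=0$.
One can select an option for all but $O(1)$ choosers so that
$X(\lambda)\le x(\lambda)$ and
\begin{align}
 |X(f)-x(f)|&=O(F\log(2N)),\label{eq:two}\\
 X(f)-x(f)&\le O\bigl(F\log(2+x(f_N))\bigr),\label{eq:one}\\
 |X(\varphi_t)-x(\varphi_t)|&=O\bigl(\sqrt{AV}\,H^{3/2}\bigr)\label{eq:profile}
\end{align}
for every member $f$ of a chain $(f_1,\ldots,f_N)$ and every $t$.
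\end{lemma}

\begin{proof}
We modify the probabilities in rounds. An option is \emph{alive} if its
probability lies strictly between zero and one. Norms are taken over the $k$
alive options. While $k\ge300$, form at least $k/3$ disjoint pairs of alive
options, each belonging to one chooser. Keep the total probability of each
pair fixed, and parametrize its split by a number in $[-1,1]$. By
Lemma~\ref{lem:LM}, we can bring at least $k/6$ probabilities to zero while
fixing the expected sums of any $k/100$ functions, and while changing those of
$2^{10H}$ further functions $f$ by $O(\sqrt H\,\|f\|_2)$. There are $O(H)$
rounds.

In every round we fix $\lambda$. Next, scan the $\varphi_t$ in order, making
$\varphi_t$ a \emph{checkpoint} if its $\ell_1$ distance from the previous
checkpoint, initially zero, exceeds $300V$. There are at most $k/300$
checkpoints, and we fix them. Any other $\varphi_t$ is at $\ell_2$ distance at
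most $\sqrt{300AV}$ from the previous checkpoint. We use these differences as
the further functions, which gives the bound in \eqref{eq:profile} over all
rounds.

For a chain with $\|f_N\|_1>600FN$, fix all its members. Once this inequality
fails, divide the remaining rounds into epochs for that chain. At the start of
an epoch, choose checkpoints by the same scan with threshold $600F$, and fix
them throughout the epoch. The epoch ends when $\|f_N\|_1$ has halved. An epoch
that starts with $\|f_N\|_1\le600F$ has no checkpoints and never ends. In each
round a chain uses at most $2\|f_N\|_1/(600F)$ fixed functions, so all chains
together use at most $k/300$. Over an epoch every probability changes by at
most one, so the expected sum of each member changes by at most $600F$. There
are $O(\log(2N))$ epochs.

When $k<300$, omit the choosers that still have alive options. This does not
increase the sum of $\lambda$, and it preserves \eqref{eq:two} and
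\eqref{eq:profile}.

For \eqref{eq:one}, add for each chain a subchain. It consists of the last
member with $x(f)\le j$, if there is one, for each
$j=0,\ldots,\lceil x(f_N)\rceil$. This at most doubles $F$. Every member $f$ is
dominated by a member $f'$ of the subchain with $x(f')\le x(f)+1$, and
\eqref{eq:two} applies to $f'$.
\end{proof}

\begin{corollary}[Plain rounding]\label{cor:plain}
Let $p$ be positive and nonincreasing. Suppose there are $r$ choosers, and each
option is either a symbol $\bot$ or a request $B$ with $p(B)\le20$. There is a
selection with $X(\lambda)\le x(\lambda)$ whose total load at every $g$ exceeds
the expected load by at most $O(\log(2r))/p(g)$. The number of choosers that
receive $\bot$ or are omitted exceeds the expected number of $\bot$'s by $O(1)$.
\end{corollary}

\begin{proof}
The goods with $2^j\le p(g)<2^{j+1}$ form an interval. Take the chain that
counts, with weight $2^j$, the requested elements in its prefixes. Also take
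the indicator of $\bot$ as a chain of length one. By \eqref{eq:one}, the excess
count in a prefix of interval $j$ is $O(2^{-j}\log(2r))$. Sum over
$j\ge\lfloor\log_2p(g)\rfloor$.
\end{proof}

\section{An APS Allocation with Nearly Logarithmic Slack}

We now prove Proposition~\ref{prop:core}. Apply Lemma~\ref{lem:prices} with
$\kappa_0$ a sufficiently large constant times $\log H$. Agent $i$ chooses $P$
with probability $x_{iP}$, and chooses $\bot$, meaning that she is discarded,
otherwise. By part (c) of the lemma, it suffices to achieve
\begin{equation}\label{eq:goal}
\begin{gathered}
 \sum_{i\notin Z}L_{B_i}(g)\le\sum_{i,P}x_{iP}L_P(g)+\frac\kappa{p(g)}\quad(g\in[m]),\\
 \sum_{i\notin Z}\lambda_{P_i}\le x(\lambda),\qquad |Z|\le x_\bot+O(H\log^4H).
\end{gathered}
\end{equation}
If $\Gamma\ge H^3$, then $\kappa\ge H^2/3$, and Corollary~\ref{cor:plain} gives
\eqref{eq:goal} with $B_i=P_i$. Assume from now on that $\Gamma<H^3$, and set
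\[
 Y=H^5,\qquad Q=YH^7.
\]

\subsection{Layers, Chunks, and Pieces}

Call $g$ \emph{coarse} if $p(g)>1/(YH)$, and put $k(g)=1$. Otherwise call $g$
\emph{fine}, and let $k(g)$ be the power of two with $1\le Yp(g)k(g)<2$. In
that case $H\le k(g)<2^H$. The goods with a common value of $k$ form an
interval, called a \emph{layer}. There are at most $H$ layers. The
\emph{weight} of $g$ is $\omega(g)=1/k(g)$, so
\begin{equation}\label{eq:weight}
 \omega(g)\le Yp(g)<2\omega(g)\qquad\text{for fine }g.
\end{equation}

Fix $P$ with $x_{iP}>0$. Within each layer, split its goods in order into
\emph{chunks} of $k$ goods, leaving fewer than $k$ over. A chunk has weight
one, and it \emph{ends} at its last good. Since $p(P)\le5$, the fine goods of
$P$ have weight at most $5Y$, and $P$ has at most $5YH$ chunks. Rank all its
chunks by decreasing value to $i$. Those with rank in $[2^h,2^{h+1})$ form
\emph{class} $h$. Let $h_*=O(\log H)$ be the number of possible classes.

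Give the fine layers distinct labels modulo $H$. Replace $P$ by $H$ options of
probability $x_{iP}/H$, one for each offset modulo $H$. In each option, color
the $j$th good of $P$ by $j$ plus the offset. For fine layers $A$ and $A'$ with
chunk sizes $k<k'$, define \emph{pieces} as follows.
\begin{itemize}
\item Each good of $P\cap A$ whose color is the label of $A'$ is a piece with
destination $A'$.
\item In each chunk in $A'$, the $k'/H$ goods whose color is the label of $A$
are split into $k/H$ pieces of $k'/k$ goods, with destination $A$.
\end{itemize}
All pieces of an option are disjoint. Each lies inside one chunk or is disjoint
from all chunks.

The \emph{source} of a piece $U$ is its last good. If $g$ is its first good,
its \emph{target} is the last good $g'$ of its destination with
$k(g')v_i(g')\ge k(g)v_i(g)$. Pieces without a target are ignored. To
\emph{exchange} $U$ is to replace it by $\omega(U)k(g')$ copies of $g'$. This
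number is an integer. An exchange preserves weight, does not decrease value,
and by \eqref{eq:weight} at most doubles size.

\subsection{The Structure of Stable Sets}

Let $g,g'$ lie in different fine layers. Define $R_{g,g'}$ to be the total
weight of an option's pieces whose source is at or before $g$ in the layer of
$g$, and whose target is at or after $g'$ in the layer of $g'$. Write
\[
 g\to g'\quad\text{if}\quad x(R_{g,g'})\ge Q/(8H).
\]
A set $S$ of goods is \emph{initial} if it meets every layer in a prefix. It is
\emph{stable} if, in addition, $g\in S$ and $g\to g'$ imply $g'\in S$. We will
see that exchanges can relieve an overload on any initial set that is not
stable. Let $\Phi(g)$ be the number of stable sets containing $g$. It is
nonincreasing within each layer.

The \emph{mass} of a chunk is the probability of its option. Split each fine
layer into \emph{cells} by repeatedly removing the shortest prefix that
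contains whole chunks of total mass at least $Q$. These cells are \emph{full};
any remainder is one further cell. Every good is used with total probability at
most one. Hence each cell contains chunks of mass at most $Q+1$, and a full
cell has weight at least $Q$.

\begin{claim}[Exchange in one direction]\label{cl:dich}
Let $C=[g_1,g_2]$ be a full cell, and let $J=[g_3,g_4]$ be an interval in an
earlier fine layer with $\omega(J)\ge\omega(C)/2$. Then $g_2\to g_3$ or
$g_4\to g_1$.
\end{claim}

\begin{proof}
Let $I$ be the set of agents with $k(g_3)v_i(g_3)\ge k(g_1)v_i(g_1)$.
Suppose they own chunks of mass at least $Q/2$ inside $C$. A $1/H$ fraction of
each such chunk consists of pieces destined for the layer of $J$, and their
targets are at or after $g_3$. Thus $g_2\to g_3$.

Otherwise, the agents outside $I$ own such mass, so
$\sum_{i\notin I}b_i\,\omega(C)\ge Q/2$. Under the distributions $D_i$, their
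expected weight in $J$ is $\sum_{i\notin I}b_i\,\omega(J)\ge Q/4$. By
Lemma~\ref{lem:prices}(b) and \eqref{eq:weight}, passing to $x$ removes weight
at most $2Y\Gamma\le Q/8$. Each remaining good is, with probability $1/H$, a
piece destined for the layer of $C$. Its target is then at or after $g_1$. Thus
$g_4\to g_1$.
\end{proof}

\begin{claim}[No inversions]\label{cl:inv}
Let $S$ be stable. Let $J$ and $J'$ be intervals, each within a fine layer,
with $J\cap S=\varnothing$ and $J'\subseteq S$. Suppose each contains a full
cell whose weight is at most twice that of the other interval. Then
$\min_J\Phi<\max_{J'}\Phi$.
\end{claim}

\begin{proof}
We find $g\in J$ and $g'\in J'$ such that every stable set containing $g$
contains $g'$. Since $S$ contains only $g'$, this gives $\Phi(g)<\Phi(g')$. If
the intervals share a layer, any $g,g'$ work. Otherwise, shrink the interval in
the later layer to its cell and apply Claim~\ref{cl:dich}. Stability forbids an
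arrow from $J'$ to $J$, so there is an arrow $g\to g'$ from $J$ to $J'$.
\end{proof}

The \emph{level} of a full cell $C$ is
$\lfloor\log_2\omega(C)\rfloor\in\{0,\ldots,H-1\}$. In each fine layer, collect
consecutive cells into a \emph{group} until two full cells have the same level,
and then start a new group. Each group has at most $H+1$ cells. A group that
ends with such a repetition is an \emph{atom}; only the last group of a layer
can fail to be one. The two cells of equal level are the atom's \emph{left} and
\emph{right} cells, and their level is its level. Its \emph{score} is the value
of $\Phi$ at the last good of its left cell. Thus $\Phi$ is at least the score
on the left cell and at most the score on the right cell.

Sort all atoms by decreasing score, breaking ties once and for all. For each
dyadic interval $V\subseteq\{0,\ldots,H-1\}$, let $\mathcal L_V$ be the sublist
of atoms with level in $V$. Relative to a stable set $S$, an atom is
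\emph{inner} if it lies in $S$, \emph{outer} if it avoids $S$, and \emph{cut}
otherwise. At most $H$ atoms are cut.

\begin{claim}[Stable sets are nearly prefixes]\label{cl:prefix}
For every stable $S$ and every $V$, some prefix $\Pi_V$ of $\mathcal L_V$
differs from the set of inner atoms of $\mathcal L_V$ in at most $3H2^{|V|}$
atoms. If $|V|=1$, it can be chosen to contain all these inner atoms and no
outer atom.
\end{claim}

\begin{proof}
Take an outer atom and an inner atom of the same level. Apply
Claim~\ref{cl:inv} to the left cell of the first and the right cell of the
second. The inner atom has strictly larger score, which settles $|V|=1$.

Now let $V=\{j,\ldots,j+s-1\}$ and $N=H2^s$. If $\mathcal L_V$ has fewer than
$N$ outer atoms, take the whole list. Otherwise let $\Pi_V$ end at the $N$th
outer atom, of score $\tau$. It suffices to show that fewer than $N$ inner
atoms follow it.

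Suppose not. Then $2^s$ of the first $N$ outer atoms share a layer, and so do
$2^s$ of the later inner atoms. Let $J$ be the interval spanned by the left
cells of the former, and $J'$ the interval spanned by the right cells of the
latter. Both have weight at least $2^{j+s}$ and contain a full cell of smaller
weight. Also $J\cap S=\varnothing$, $J'\subseteq S$, and
$\min_J\Phi\ge\tau\ge\max_{J'}\Phi$. This contradicts Claim~\ref{cl:inv}.
\end{proof}

\subsection{Selecting Configurations}

Let $e_{h,S}$ count an option's class-$h$ chunks that end in $S$. For a
selection, put $\Delta_h(S)=X(e_{h,S})-x(e_{h,S})$. This is additive in $S$.
Let $\nu(S)$ be the number of fine layers that meet $S$. For fine $g$, let $T_g$
be the prefix of its layer ending at $g$, and let $r_g(P)$ be the fractional
part of $\omega(P\cap T_g)$. Thus
\begin{equation}\label{eq:saw}
 \omega(P\cap T_g)=\sum_he_{h,T_g}(P)+r_g(P).
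\end{equation}

\begin{claim}[Selection]\label{cl:select}
There is a selection with $X(\lambda)\le x(\lambda)$ that discards at most
$x_\bot+O(\log^2H)$ agents and satisfies:
\begin{enumerate}
\item[(a)] $X(r_g)\le x(r_g)+Y$ for every fine $g$;
\item[(b)] $X(R_{g,g'})\ge YH^6/9$ whenever $g\to g'$;
\item[(c)] $\Delta_h(S)\le YH^4$ for every initial $S$ and every $h$;
\item[(d)] $\Delta_h(S)\le Y\nu(S)+O(2^hH\log^3H)$ for every stable $S$ and every $h$.
\end{enumerate}
\end{claim}

\begin{proof}
Call a fine chunk \emph{short} if it lies in one cell, and \emph{long}
otherwise. Split each list $\mathcal L_V$ into consecutive \emph{segments} of
$6H4^{|V|}$ atoms, the last possibly shorter. We apply Lemma~\ref{lem:round}.
For each class $h$, take the following chains, scaled by $2^{-h}$:
\begin{enumerate}
\item for each layer, the numbers of class-$h$ chunks ending in its prefixes;
\item for each group, the numbers of short class-$h$ chunks ending in its prefixes;
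\item for each segment, the numbers of class-$h$ chunks ending in its first few atoms.
\end{enumerate}
Add the indicator of $\bot$. For each dyadic rectangle in $[m]^2$, add as a
chain of length one the weight of the pieces whose (source, target) pair lies
in it, scaled by $1/(YH^2)$. Each pair lies in $O(H^2)$ dyadic rectangles. An
option has at most $2^h$ chunks of class $h$, and each atom lies in $O(\log H)$
lists. We may therefore take $F=O(\log^2H)$.

As the sequence $(\varphi_t)$, list first the functions $r_g$ in order of $g$.
Then, class by class and group by group, list the numbers of long chunks ending
in the prefixes of the group. An option has at most one long chunk ending in
each cell, so all values lie in $[0,H+1]$. Their total increase is at most
$10Y$, so their total variation is at most $20Y$. The error in
\eqref{eq:profile} is $O(\sqrt Y H^2)\le Y$, which gives (a).

The function $R_{g,g'}$ is a sum over $O(H^2)$ dyadic rectangles, so its error
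is $O(FYH^4)$. This gives (b). Each layer prefix has error $O(2^hFH)$, and
$2^h\le5YH$. This gives (c).

For (d), write $S$ as the disjoint union of a prefix of the coarse layer, the
inner atoms, and at most one prefix of a group in each fine layer that it
meets. The coarse prefix contributes $O(2^hFH)$. The short chunks of a group
have mass at most $(H+1)(Q+1)$. By \eqref{eq:one} and \eqref{eq:profile}, each
group prefix therefore contributes at most $O(2^hF\log H)+Y$.

It remains to treat the inner atoms. We identify a set of atoms with its union.
Let $V_0=\{0,\ldots,H-1\}$, and let $V^+$ be the dyadic parent of $V\ne V_0$.
The prefixes of Claim~\ref{cl:prefix} telescope:
\[
 \sum_{|V|=1}\Delta_h(\Pi_V)=\Delta_h(\Pi_{V_0})
 +\sum_{V\ne V_0}\bigl(\Delta_h(\Pi_V)-\Delta_h(\Pi_{V^+}\cap\mathcal L_V)\bigr).
\]
The two sets in the term for $V$ are prefixes of $\mathcal L_V$, and they differ
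in at most $6H4^{|V|}$ atoms. Their difference meets at most two segments. By
\eqref{eq:two}, the term is $O(2^hF(|V|+\log H))$ in absolute value. The same
bound holds for $V_0$, whose list is a single segment. There are $H/s$ dyadic
intervals of length $s$, so the total is $O(2^hFH\log H)$.

The left side counts the inner atoms and at most $H$ cut atoms. A single atom
has error $O(2^hF\log H)$ in absolute value, again by \eqref{eq:two}. Removing
the cut atoms and adding all contributions proves (d).
\end{proof}

\subsection{Exchanging and Repairing}

Fix the selection of Claim~\ref{cl:select}. We first remove its overload at the
cost of deleting a few chunks, and then compensate their owners.

\begin{claim}[Exchanging]\label{cl:flow}
One can delete $O(2^hH\log^3H)$ selected chunks of each class $h$, exchange some
of the remaining pieces, and discard $O(1)$ further agents, so that the total
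load at every $g$ is at most $\sum_{i,P}x_{iP}L_P(g)+O(\log H)/p(g)$.
\end{claim}

\begin{proof}
Fix $h$. Build a network on the goods, with a unit of demand at the end of each
selected class-$h$ chunk. Good $g$ can absorb $x(e_{h,\{g\}})$ units, and an
additional $Y$ units if it is the first good of a fine layer. Add an arc of
infinite capacity from each good to its predecessor in the same layer.

\paragraph{Deleting chunks.}
Temporarily add an arc of infinite capacity for each arrow $g\to g'$. The sets
with no outgoing infinite arc are the stable sets. By max-flow min-cut and
Claim~\ref{cl:select}(d), all but $O(2^hH\log^3H)$ units of demand can be
routed. If $u$ units remain unrouted in a layer, delete the $\lceil u\rceil$
selected class-$h$ chunks that end first in it. In each prefix of the layer,
the remaining demand is at most the routed demand. Thus every stable set can
absorb its own remaining demand. Over all classes, at most $YH^3$ chunks are
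deleted.

\paragraph{Fractional exchanges.}
Replace the temporary arcs as follows. For each selected piece $U$ outside the
deleted chunks, add an arc from its source to its target with capacity
$\omega(U)/h_*$. If an initial set $S$ is not stable, some arrow leaves it. By
Claim~\ref{cl:select}(b), the arcs leaving $S$ then have capacity at least
$(YH^6/9-YH^3)/h_*\ge YH^4$. By Claim~\ref{cl:select}(c), this covers the excess
demand of $S$. Hence all remaining demand can be routed.

Add the flows of all classes, and exchange each piece $U$ with probability equal
to the flow on its arc divided by $\omega(U)$. Consider a fine prefix $T_g$. A
deleted chunk ending in $T_g$, or an exchanged piece with source in $T_g$, lies
entirely in $T_g$. By flow conservation, \eqref{eq:saw}, and
Claim~\ref{cl:select}(a), the expected requested weight in $T_g$ is at most
\[
 \sum_h\bigl(x(e_{h,T_g})+Y\bigr)+X(r_g)
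 \le\sum_{i,P}x_{iP}\,\omega(P\cap T_g)+(h_*+1)Y.
\]
Prefixes of the coarse layer have no excess, since they are stable and receive
no exchanges. Chunk sizes grow geometrically from layer to layer. The expected
excess load at a fine $g$ is therefore at most
$2(h_*+1)Yk(g)=O(\log H)/p(g)$.

\paragraph{Integral exchanges.}
A piece and its replacement have size at most $2/Y$. Apply
Corollary~\ref{cor:plain} with the pieces as choosers and $Yp$ in place of $p$.
The load increases by $O(H)/(Yp(g))\le1/p(g)$. Discard the owners of the $O(1)$
omitted pieces.
\end{proof}

We regard each surviving chunk as including the replacements of its exchanged
pieces. Its value has not decreased. Each agent's current request has size at
most $10$.

\begin{claim}[Repairing]\label{cl:repair}
After discarding $O(H\log^4H)$ further agents, every remaining agent can be
given a request worth at least $v_i(P_i)$. The total load at each $g$ increases
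by at most $O(\log H)/p(g)$.
\end{claim}

\begin{proof}
Let $\delta_i$ be the sum of $2^{-h}$ over the deleted chunks of agent $i$,
where $h$ is the class of the chunk. Then $\sum_i\delta_i=O(H\log^4H)$. Discard
the agents with $\delta_i\ge1/2$.

Suppose $0<\delta_i<1/2$, and take a deleted chunk of class $h$. Among the
chunks ranked no lower than it, at most $2^h\delta_i$ are deleted, so at least
$2^{h-1}$ survive. Assign it uniformly to these survivors. In total, each
survivor receives at most $2\delta_i<1$. This fractional matching is a convex
combination of polynomially many (in $H$) matchings that cover the deleted
chunks. Given such a matching, replace each deleted chunk by a second copy of
its partner. The resulting request is worth at least $v_i(P_i)$ and has size at
most $20$.

Let the agent choose $\bot$ with probability $2\delta_i$, and a request from this
distribution otherwise. Each element of her current request is used at most
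$(1-2\delta_i)(1+2\delta_i)\le1$ times in expectation, so the expected load does
not increase. At most $YH^3$ agents are involved. Corollary~\ref{cor:plain}
concludes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:core}]
Claims~\ref{cl:select}--\ref{cl:repair} give the last two inequalities of
\eqref{eq:goal}, and excess load $O(\log H)/p(g)$. The implied constant does not
depend on $\kappa_0$. Our choice of $\kappa_0$ therefore gives the first
inequality as well.
\end{proof}

\subsection{Constructing the Allocation}\label{sec:final}

\begin{proof}[Proof of Theorem~\ref{thm:aps}]
Ignore the agents with APS zero. For the others, put
$u_i(g)=\min\{v_i(g)/\APS_i(b_i),1\}$. Every bundle in the certificate of
Lemma~\ref{lem:cert} has $u_i$-value at least one. Taking expectations gives
$u_i(M)\ge1/b_i$. It suffices to give every agent $u_i$-value at least one.

First consider the agents with entitlements in $(c^2,c]$, for a small $c$. Let
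$W_c$ be their total entitlement. There are at most $c^{-2}$ of them. Put
$m_0=\min\{m,\lfloor c^{-4}\rfloor\}$ and $T=M\setminus[m_0]$. Turn each
certificate bundle $P$ into the configuration $P\cap[m_0]$ with
\[
 \lambda_P=u_i(P\cap T)/u_i(T),
\]
interpreted as zero if $u_i(T)=0$. Then $\E[\lambda_P]\le b_i$. Add goods of
$[m_0]$ at random to make their marginals exactly $b_i$. By Carath\'eodory's
theorem, reduce the support to $m_0+2$ configurations while preserving these
marginals and $\E[\lambda_P]$. Apply Proposition~\ref{prop:core} to the
valuations $u_i$ on $[m_0]$.

For $i\notin Z$, add to $B_i$ the request in $T$ whose load at $g>m_0$ is
$\lceil\lambda_{P_i}(g-m_0)\rceil$. By \eqref{eq:parts}, this addition is worth
at least $\lambda_{P_i}u_i(T)$, so the total value is at least one. Give each
$i\in Z$ the request with load $\lfloor2cg\rfloor$. By \eqref{eq:parts}, it is
worth at least $2c\,u_i(M)-u_i(1)\ge1$. The total load is at most $W'g$ for
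$g\le m_0$, and at most $W'g+c^{-2}\le(W'+c)g$ for $g>m_0$. Thus these agents
have satisfactory requests of total load at most
\[
 \bigl(W_c+O(c\,\Lambda(1/c))\bigr)g.
\]

Now let $c=\alpha\varepsilon/\Lambda(8/\varepsilon)$, and apply this conclusion
with $c,c^2,c^4,\ldots$ in turn. The error terms decrease geometrically, so the
total load of all agents is at most $(W+O(c\,\Lambda(1/c)))g$. For a
sufficiently small constant $\alpha$, this is at most $(W+\varepsilon)g\le g$.
Observation~\ref{obs:hall} gives the allocation.
\end{proof}

\section{Logarithmic Hardness}\label{sec:hard}

We prove Theorem~\ref{thm:hard}. The notation of this section is independent of
the preceding ones, and the goods need not be ordered.

There are agent types $0,1,\ldots,\ell$. Type $a\ge1$ pays a small overhead in
almost every bundle of her partition. Paying it releases small goods, called
grains, and she recovers the overhead by gathering them into large clusters. We
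include just enough agents of type $a$ to release half a cluster. Completing the
cluster is expensive, and half-clusters of different types cannot be combined.
Each type therefore causes a constant loss, which we certify by prices.

\subsection{The Goods}

Let $n$ be sufficiently large, and let $\ell$ be the largest integer with
$2^{53\ell+1}\le n$. Put $d=n+\lfloor\ell/1000\rfloor$. Let $T$ be the largest
multiple of $2^{49\ell}$ not exceeding $d-2^{49\ell}$, so that
$2^{53\ell}\le T=O(2^{53\ell})$. Define
\[
 f=\tfrac1{64},\qquad G=2^{5\ell},\qquad B=2^{6\ell},\qquad
 \mu=2^{-32\ell},\qquad \gamma=\mu/B^2=2^{-44\ell},
\]
and, for $1\le a\le\ell$,
\[
 R_a=8^a,\qquad K_a=2^{23\ell}8^a,\qquad N_a=R_aK_a,\qquad u_a=2\mu T/N_a.
\]
Then $2f/K_a<u_a\le f/8$. Some goods carry an \emph{amount} of one of the
\emph{commodities} $0,\ldots,\ell$. All amounts will be multiples of $\gamma$.

\paragraph{Small goods.}
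For $1\le a\le\ell$, there are $N_a$ \emph{grains} $z_a$. For $0\le a\le\ell$,
there are $T$ copies of each of two \emph{markers} $\beta_a^+$ and $\beta_a^-$.
Their amounts, in commodity $a$, are
\[
 \omega(\beta_a^\pm)=\mu\left(1\pm\Bigl(\frac aB+\frac{\ell^2+1-a^2}{B^2}\Bigr)\right).
\]

\begin{claim}[Markers]\label{cl:markers}
A multiset of markers with total amount $2\mu$ is a pair
$\{\beta_a^+,\beta_a^-\}$. A multiset with total amount $G\omega(\beta)$
consists of $G$ copies of $\beta$.
\end{claim}

\begin{proof}
Associate with $\beta_a^\pm$ the point $\pm(a,\ell^2+1-a^2)$. Either multiset
has at most $3G$ elements, and $B>8G(\ell^2+1)$. Comparing base-$B$ digits
shows that it has the same cardinality and the same sum of points as the
claimed multiset. The points are distinct extreme points of the convex set
$\{(x,y):|y|\le\ell^2+1-x^2\}$, and two of them sum to zero only if they belong
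to a pair $\beta_a^+,\beta_a^-$. Both statements follow.
\end{proof}

\paragraph{Large goods.}
The large goods are \emph{heads}, \emph{fillers}, \emph{anchors}, and
\emph{tokens}. There are $R_\ell$ heads and $2\mu T/f+R_\ell$ fillers. An anchor
has at most three \emph{slots}, each with a \emph{tag}. A token has a tag and an
amount. Each tag belongs to one commodity. We start with the following anchors.
Each slot is described by its commodity and a menu of amounts.
\begin{center}
\begin{tabular}{@{}llll@{}}
\toprule
Anchor & Copies & First slot & Second slot\\
\midrule
main & $T$ & & \\
store for $\beta=\beta_a^\pm$ & $T/G$ & $a$;\ $\{0,\,G\omega(\beta)\}$ & \\
holder $a$, $1\le a\le\ell$ & $N_a$ & $a$;\ $\{0,\,-u_a\}$ & $0$;\ $\{0,\ 2f/K_a,\ u_a+f/(2K_a)\}$\\
mint & $2\mu T/f+R_\ell$ & $0$;\ $\{0,\,-f\}$ & \\
\bottomrule
\end{tabular}
\end{center}
Each slot of each kind of anchor in the table has its own tag. Suppose the
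anchor has $N$ copies and the menu has $j$ entries. Create $N$ tokens of this
tag for each entry. Also create $(j-1)N$ \emph{converter} anchors with two
slots, one with this tag and one with the \emph{bank tag} of the same
commodity. Each commodity also has \emph{bank} anchors, with three slots of its
bank tag. We specify their number and the bank tokens below.

\subsection{One Partition for Each Type}

For each type $r$, \emph{plan $r$} forms one bundle around every head and every
anchor in the table, as follows.
\begin{itemize}
\item Each main anchor takes $\beta_r^+$ and $\beta_r^-$.
\item Each store for $\beta=\beta_r^\pm$ takes the token $G\omega(\beta)$. Every
other store takes the token $0$ and $G$ copies of its marker.
\item Holder $a$ takes the tokens $(0,0)$ and one grain $z_a$ if $a>r$. It takes
$(-u_a,\,u_a+f/(2K_a))$ if $a=r$, and $(0,\,2f/K_a)$ if $a<r$.
\item If $r\ge1$, then $R_r$ heads take $K_r$ grains $z_r$ each. Every other head
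takes a filler.
\item Exactly $J_r$ mints take the token $-f$ and a filler, and the others take
the token $0$. Here $J_0=2\mu T/f$, and $J_r=J_0+R_r/2+2\sum_{1\le a<r}R_a$ for
$r\ge1$.
\end{itemize}
There are enough fillers because $J_r\le J_0+R_r$ for $r\ge1$. In each commodity,
the amounts of the tokens used sum to zero. Indeed, the stores contribute
$2\mu T$ in commodity $r$. If $r\ge1$, the first slots of holder $r$ cancel this
amount. In commodity $0$, the stores and holders contribute $fJ_r$, which the
mints cancel.

Each unused token will go to a converter, together with a bank token of the
opposite amount. The next claim lets the banks take all remaining tokens. A
multiset of numbers is \emph{symmetric} if it is a union of pairs $\{y,-y\}$.

\begin{claim}[Balancing]\label{cl:bank}
Let $\bar y=2^k\gamma$ with $k\ge1$. Let $E$ be a zero-sum multiset of $q$
multiples of $\gamma$ in $[-\bar y,\bar y]$, with $j$ distinct values. There is a
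symmetric multiset $E'$ of $O(qk)$ such numbers, with $O(jk)$ distinct values,
such that $E\uplus E'$ splits into zero-sum groups of size at most three.
\end{claim}

\begin{proof}
We can replace $y,y'$ by $y+y'$, by adding the pair $\pm(y+y')$ and removing the
group $\{y,y',-y-y'\}$. Similarly, we can replace $y+y'$ by $y,y'$, by adding two
pairs and removing one group. Remove the zeros, and split every other element
into signed powers of two by peeling off its binary digits. Then repeatedly
remove opposite pairs, and merge equal elements of absolute value below
$\bar y$. At the end, the absolute values below $\bar y$ are distinct powers of
two, and the elements of absolute value $\bar y$ have one sign. Since the sum is
zero, nothing remains. There are $O(qk)$ steps, and $O(jk)$ values occur.
\end{proof}

Fix a commodity. Put $\bar y=f$ if it is commodity $0$, and $\bar y=f/8$
otherwise. Let $E_r$ be the multiset of negated amounts of its tokens unused in
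plan $r$. The cardinality and sum of $E_r$ do not depend on $r$. Apply
Claim~\ref{cl:bank} to $E_0\uplus(-E_r)$ to obtain $E'_r$. Create bank tokens
with the amounts
\[
 E_0\uplus\biguplus_{r=0}^{\ell}\bigl(E_r\uplus(-E_r)\uplus E'_r\bigr).
\]
Plan $r$ uses $E_r$ in the converters. The remaining tokens split into zero-sum
groups of size at most three, and their number $A$ does not depend on $r$. Create
$A$ bank anchors and $2A$ further bank tokens of amount zero. Every plan can now
fill all bank slots with zero-sum triples.

The number of large goods other than main anchors is at most
$\operatorname{poly}(\ell)\,T/G\le2^{49\ell}$. Add \emph{blank} anchors, with no
slots, until the anchors and heads number exactly $d$. Each blank forms a bundle
by itself. Every plan now has $d$ bundles, and plan $0$ uses all goods. There
are $\operatorname{poly}(\ell)$ kinds of large goods, and at most $2^{50\ell}$
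large goods are not main anchors.

\subsection{The Valuations}

Choose a number $\xi_\tau\in[1/10,1/9]$ for each tag $\tau$. The \emph{base
value} $w$ is $1$ for a head, $f$ for a filler, $\xi_\tau+y$ for a token with tag
$\tau$ and amount $y$, and $1-\sum\xi_\tau$ for an anchor, where the sum is over
its slots. Every large good has base value at least $f$, and every anchor has
base value at least $2/3$. A set of large goods is \emph{balanced} if, for every
tag, it has as many tokens as slots.

\begin{claim}[Generic tags]\label{cl:generic}
The numbers $\xi_\tau$ can be chosen so that every unbalanced set $Q$ of large
goods has $|w(Q)-1|\ge2^{-\ell}$.
\end{claim}

\begin{proof}
Choose them independently and uniformly. A set of more than $128$ goods has base
value above $2$. Up to kinds, there are $\operatorname{poly}(\ell)$ smaller sets.
For an unbalanced set, $w(Q)$ has a nonzero integer coefficient on some
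$\xi_\tau$, so it fails with probability at most $180\cdot2^{-\ell}$. A union
bound concludes the proof.
\end{proof}

Fix such a choice. For a small $\sigma>0$, type $r$ values the small goods by
\[
 v_r(z_a)=\begin{cases}\sigma^a,&a\ge r,\\0,&a<r,\end{cases}
 \qquad
 v_r(\beta_a^\pm)=\omega(\beta_a^\pm)\,\sigma^{\ell+1}-\mathbf 1_{\{a\ne r\}}\,\sigma^{\ell+2}.
\]
She values each large good at its base value minus a \emph{deficit}. The deficit
is $2\mu\sigma^{\ell+1}$ for a main anchor, $Gv_r(\beta)$ for a store for $\beta$,
and $\sigma^a$ for holder $a$. For a head it is $K_r\sigma^r$ if $r\ge1$, and $f$
if $r=0$. All other deficits are zero.

The value of each bundle is a polynomial in $\sigma$. Take $\sigma$ so small that
every comparison of such a value with $0$ or $1$ is decided by the lowest-order
nonzero coefficient of the difference. All values are then nonnegative. Each
bundle of plan $r$ either has $v_r$-value exactly one or has value above one
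already at order $\sigma^0$. Therefore
\begin{equation}\label{eq:mmsone}
 \MMS_r(d)\ge1\qquad(0\le r\le\ell).
\end{equation}

\subsection{A Family of Price Certificates}

Fix any $p_1,\ldots,p_\ell\in\{1/4,2\}$. Put $\rho_0=y_0=0$ and, for $a\ge1$,
\[
 s_a=\frac{p_af}{K_a},\qquad
 \rho_a=\frac{f/(2K_a)-s_a}{u_a},\qquad
 y_a=2\mu\rho_a=\Bigl(\frac12-p_a\Bigr)\frac{fR_a}{T}.
\]
The parameters give
\begin{equation}\label{eq:sizes}
 2^{-23\ell}\ge s_1\ge\cdots\ge s_\ell\ge4G\mu,\qquad
 |\rho_a|\le\rho:=2^{-18\ell},\qquad |y_a|\le2^{-50\ell}.
\end{equation}
Define prices $\pi$ as follows. A grain $z_a$ costs $s_a$, and a marker
$\beta=\beta_a^\pm$ costs $(1+\rho_a)\omega(\beta)$. A token with tag $\tau$ and
amount $y$ in commodity $a$ costs $\xi_\tau+(1+\rho_a)y$. A filler costs $f$, and
a head costs $1-f$. An anchor costs its base value minus a \emph{discount}. The
discount is $2\mu$ for a main anchor, $G\pi(\beta)$ for a store for $\beta$, $s_a$
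for holder $a$, and zero otherwise. Every bundle of plan $0$ costs exactly one,
so
\begin{equation}\label{eq:total}
 \pi(M)=d.
\end{equation}

\begin{claim}[Acceptable bundles are expensive]\label{cl:dual}
Let $v_r(P)\ge1$, and let $Q$ be the set of large goods in $P$.
\begin{enumerate}
\item[(a)] If $Q$ is a single head, then $r\ge1$ and $\pi(P)\ge1+(p_r-1)f$.
\item[(b)] If $Q$ contains only main anchors, then $\pi(P)\ge1+y_r$.
\item[(c)] In every other case, $\pi(P)\ge1$.
\end{enumerate}
\end{claim}

\begin{proof}
We must have $w(Q)\ge1$. A single head is acceptable only with $r\ge1$ and at
least $K_r$ grains $z_r$, which proves (a). A head together with any other large
good costs at least one. So assume that $Q$ contains no head.

The price of every other large good is within $2^{-18\ell}$ of its base value. If
$w(Q)\ge1+2^{-\ell}$, then $\pi(Q)\ge1+2^{-\ell-1}$, and we are done. Otherwise $Q$
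is balanced, by Claim~\ref{cl:generic}, and has at most one anchor. If it has
none, it consists of fillers and $\pi(Q)=w(Q)$. Hence assume that $Q$ consists of
one anchor, one token for each of its slots, and possibly some fillers.

If the anchor is a blank, a mint, or a converter or bank of commodity $0$, then
again $\pi(Q)=w(Q)$. For every other anchor, the token amounts have sum
$y\ge-3f/8$. Since $1\le w(Q)<1+2^{-\ell}$, there is no filler, and $y\ge0$. We
consider three cases.

\smallskip\noindent\textbf{Case 1: A converter or bank of commodity $a\ge1$.}
Here $\pi(Q)=1+(1+\rho_a)y\ge1$.

\smallskip\noindent\textbf{Case 2: Holder $a$.}
If the first token is $-u_a$, then the second is $u_a+f/(2K_a)$, and $\pi(Q)=1$ by
the definition of $\rho_a$. If the first is zero and the second is positive, then
$\pi(Q)\ge1-s_a+2f/K_a\ge1$. If both are zero, the deficit $\sigma^a$ forces $P$ to
contain a grain $z_b$ with $b\le a$. This grain costs at least $s_a$.

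\smallskip\noindent\textbf{Case 3: A store or a main anchor.}
A store with its positive token costs one. Otherwise, put $\Omega=G\omega(\beta)$
for a store for $\beta$, and $\Omega=2\mu$ for a main anchor. We need the small
goods to cost at least $(1+\rho_a)\Omega$, where $a$ is the commodity of $\beta$ in
the first case and $a=r$ in the second. Any grain suffices, by \eqref{eq:sizes}.
Without grains, the coefficient of $\sigma^{\ell+1}$ forces the markers to have
total amount at least $\Omega$. If the amount is larger, they cost at least
\[
 (1-\rho)(\Omega+\gamma)\ge(1+\rho)\Omega,
\]
since $4\rho G\mu\le\gamma$. If the amount equals $\Omega$, apply
Claim~\ref{cl:markers}. A store then has exactly $G$ copies of $\beta$. A main
anchor has a pair $\beta_b^+,\beta_b^-$, and the coefficient of $\sigma^{\ell+2}$
forces $b=r$. In both cases the cost is as required.
\end{proof}

\subsection{Choosing the Agents}

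\begin{proof}[Proof of Theorem~\ref{thm:hard}]
Take $n_a=T/(2R_a)$ agents of each type $a\ge1$, and let the other agents have
type $0$. This is possible because $\sum_an_a\le T/14<n$. Suppose there is an
$\MMS(d)$ allocation. By \eqref{eq:mmsone}, every agent receives value at least
one.

Put $p_a=2$ if some agent of type $a$ receives a bundle whose only large good is a
head, and put $p_a=1/4$ otherwise. By Claim~\ref{cl:dual}, each such bundle costs
at least $1+f$. At most $2^{50\ell}$ bundles fall outside case (b) of that claim,
and $|y_r|\le2^{-50\ell}$. Summing over the agents and using \eqref{eq:total}, we
obtain
\[
 d\ge n-1+\sum_{a=1}^{\ell}\bigl(n_ay_a+f\,\mathbf 1_{\{p_a=2\}}\bigr).
\]
Here $n_ay_a=(1/2-p_a)f/2$. The summand is therefore $f/8$ if $p_a=1/4$, and
$f/4$ if $p_a=2$. Thus $d\ge n-1+\ell/512$, which contradicts
$d=n+\lfloor\ell/1000\rfloor$ for large $\ell$. Since $\ell=\Theta(\log n)$ and
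$\MMS_i(d)$ is nonincreasing in $d$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cap}]
The lower bound is Theorem~\ref{thm:aps}. For the upper bound, apply
Theorem~\ref{thm:hard} with $n=\lfloor\eta\log(1/\varepsilon)/(4\varepsilon)\rfloor$
and $d=n+\lfloor\eta\log n\rfloor$. Give every agent entitlement
$1/d=O(\varepsilon/\log(1/\varepsilon))$. For small $\varepsilon$ we have
$2\varepsilon n\le d-n\le n$, so $W\le1-\varepsilon$. By \eqref{eq:apsmms}, there is
no APS allocation.
\end{proof}

\section{Discussion}

\subsection{The Remaining Gap}
The least excess $d-n$ that always admits an $\MMS(d)$ allocation is
$(\log n)^{1+o(1)}$. We do not determine whether it is $\Theta(\log n)$. In our
upper bound, two factors of $\log\log n$ come from the number of chain families
rounded together. One comes from the telescoping sum in Claim~\ref{cl:select},
and one from summing over the value classes in Claim~\ref{cl:repair}. Our
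counterexamples are very large, and we do not determine the smallest $n$ for
which $\MMS(n+1)$ can fail.

\subsection{Algorithms and Randomized Allocations}
Our positive results are existential, and Lemma~\ref{lem:prices} uses a fixed
point. Ezra and Garbuz~\cite{EG} also obtain polynomial-time algorithms and
ex-ante proportional lotteries under their smaller caps. We leave open whether
either is possible under the cap of Theorem~\ref{thm:aps}.

\end{document}
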